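\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\co}{\colon}
\newcommand{\smin}{\smallsetminus}
\newcommand{\uli}{\underline}
\newcommand{\emb}{\textup{emb}}
\newcommand{\virt}{\textup{virt}}
\newcommand{\config}{\mathsf{con}}
\newcommand{\fin}{\mathsf{Fin}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sA}{\mathcal A}
\newcommand{\sI}{\mathcal I}
\newcommand{\sP}{\mathcal P}
\newcommand{\sT}{\mathcal T}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title[The configuration category of a polyhedron]{The configuration category of a polyhedron\\ and the embedding problem}
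\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{57Q35, 55R80, 57R67}
\begin{abstract}
A compact polyhedron of dimension at most $d-3$ embeds in $\RR^d$ if and only if its
configuration category maps to that of $\RR^d$, and two embeddings are isotopic if and only if
they induce homotopic maps. Configurations of bounded cardinality suffice. This extends the
Haefliger--Weber criterion from the metastable range to all codimensions $\ge 3$.
\end{abstract}
\maketitle

\section{Introduction} \label{sec-intro}
The configuration category $\config(M)$ of a manifold $M$ records the spaces of finite
configurations in $M$, together with the ways in which points can be forgotten or can collide.
It comes with a reference map to $\fin$, the category of the finite sets
$\uli k=\{1,\dots,k\}$. It originates in \cite{Andrade}, and Boavida de Brito and Weiss
\cite{BWlong} made it into a tool for embedding theory. Their work on covering spaces
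\cite{BWcover} is the basis of a torus trick \cite{BWtorus}. Combined with a convergence theorem
of Krannich and Kupers \cite{KraKu}, this shows that in codimension $\ge 3$ the locally flat
embeddings of a manifold in a smooth manifold of dimension $\ge5$ are modeled by derived maps of
configuration categories.

The definition of $\config(M)$ makes sense for any space, and it is functorial for injective
maps. So one can try it on the problem for which configuration space methods were first
developed: when does a compact polyhedron $K$ of dimension $m$ embed in $\RR^d$, and when are two
embeddings isotopic?

In the metastable range the answer is classical. Following van Kampen, Shapiro, Wu and Haefliger
\cite{Haefliger}, Weber \cite{Weber} proved that for $2d\ge 3m+3$ the polyhedron $K$ embeds if
and only if there is a $\ZZ/2$-map $\emb(\uli 2,K)\to S^{d-1}$. For $2d\ge 3m+4$ the equivariant
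homotopy class of that map determines the embedding up to isotopy. The existence criterion fails
for every pair $(m,d)$ outside the metastable range with $d\ge\max\{4,m\}$; see
\cite{SeSp,FKT,SSS}. Arone and Krushkal \cite{AroKru} have constructed higher obstructions from
configurations of more points, and Tillmann \cite{Till1} has adapted manifold calculus to
polyhedra. To our knowledge, no system of configuration space obstructions has been shown to be
complete for polyhedra below the metastable range. We show here that the configuration category
is such a system whenever the codimension is at least three.

\subsection{Statement of results}
Throughout, $K$ is a nonempty compact polyhedron of dimension $m$, we have $d\ge m+3$, and
$I=[0,1]$. Configuration categories are recalled in definition~\ref{defn-con}. We also use an
elementary substitute for a map of configuration categories in which cardinalities are bounded.
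A \emph{weighted configuration} is a function $\mu\co K\to I$ with finite support. For
$x\in K^r$ and $w\in I^r$ let $\mu_{x,w}(p)=\max\{w_i\mid x_i=p\}$, where $\max\emptyset=0$.

\begin{defn} \label{defn-virt}
A \emph{$k$-fold virtual embedding} $\varphi$ of $K$ in $\RR^d$ selects an injective map
\[ \varphi_\mu\co \mu^{-1}(1)\lra \RR^d \]
for every weighted configuration $\mu$ whose support has at most $k$ elements. For each $i$, the
map $(x,w)\mapsto \varphi_{\mu_{x,w}}(x_i)$ is required to be continuous on
$\{(x,w)\in K^k\times I^k\mid w_i=1\}$. The space of all such $\varphi$ is denoted $\virt_k$,
and $\virt_\infty$ is the inverse limit of these spaces.
\end{defn}

An embedding $f$ gives an example in which $\varphi_\mu$ is the restriction of $f$. In general
the position of one point is allowed to depend on the others.

\begin{thm} \label{thm-exist}
Let $k\ge1$ be such that $k(d-m-2)\ge m-1$. The following are equivalent.
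\begin{itemize}
\item[(i)] There is a PL embedding $K\to\RR^d$.
\item[(ii)] There is a map $\config(K)\to\config(\RR^d)$ over $\fin$.
\item[(iii)] There is a $k$-fold virtual embedding of $K$ in $\RR^d$.
\end{itemize}
\end{thm}

\begin{thm} \label{thm-unique}
Let $k\ge1$ be such that $k(d-m-2)\ge m$. For PL embeddings $f_0,f_1\co K\to\RR^d$ the following
are equivalent.
\begin{itemize}
\item[(i)] They are PL ambient isotopic.
\item[(ii)] They induce maps $\config(K)\to\config(\RR^d)$ which are homotopic over $\fin$.
\item[(iii)] They determine the same path component of $\virt_k$.
\end{itemize}
\end{thm}

The case $k=1$ is general position. The case $k=2$ gives the two statements of Weber quoted
above, with the same ranges (remark~\ref{rem-two}). Three points decide embeddability when
$3d\ge 4m+5$, and $k=\max\{m,1\}$ works in both theorems for every $d\ge m+3$. The continuity
condition at collisions in definition~\ref{defn-virt} is essential. Indeed the polyhedra of
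\cite{SeSp,SSS} do not embed in $\RR^d$, but they admit maps to $\RR^d$ with arbitrarily small
point inverses. Conditions on well separated points alone cannot detect the difference.

We do not prove that every map $\config(K)\to\config(\RR^d)$ is homotopic to one induced by an
embedding, and we make no claim about higher homotopy groups. For manifolds $K$, such stronger
statements are in \cite{BWtorus,KraKu}. Our proof is independent of those papers and does not
use the Goodwillie--Klein disjunction theorems.

\medskip
The plan is to manufacture the complement of the embedding first, and the embedding afterwards.
Section~\ref{sec-few} removes the bound on cardinalities by obstruction theory, and
section~\ref{sec-nested} sets up notation for nested configurations. In section~\ref{sec-comp}
we construct spaces which behave like the complement of $K$, globally and near each cell. In
section~\ref{sec-sphere} we assemble them to a homotopy sphere containing $K$ and improve that
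to a manifold. Section~\ref{sec-iso} deals with isotopy.

Two ideas are borrowed. The description of a complement as a homotopy limit of complements of
finite sets is due to Tillmann and Weiss \cite{TillWeiss,Till2}, in the case where an embedding
is given. For an interval, our local version of it is close to the cosimplicial desuspension of
Hopkins \cite{Hopkins}. The passage from a homotopy theoretic complement to an embedding is the
method of Browder, Casson, Haefliger, Sullivan and Wall \cite[\S11]{Wall}. Stratified and
controlled forms of that method can be found in \cite{Weinberger,BryMio}.

\section{From few points to many} \label{sec-few}
We treat mapping spaces through their singular simplicial sets. A space is $(-1)$-connected if
it is nonempty.

\begin{prop} \label{prop-extend}
For $r\ge 2$, the forgetful map $\virt_r\to\virt_{r-1}$ is a fibration whose fibers are
$((r-1)(d-2)-rm)$-connected.
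\end{prop}

\proof Triangulate $K^r$ so that $\Sigma_r$ acts simplicially and the diagonals $x_i=x_j$ are
subcomplexes. Pass to the barycentric subdivision, with the vertices ordered by increasing
dimension. Let $D$ be the union of the diagonals. The coincidence pattern of a point of $K^r$ is
that of the last vertex of its carrier. So each simplex meets $D$ in an initial face, possibly
empty, and $\Sigma_r$ permutes the simplices not contained in $D$ freely.

For a subcomplex $X\subset K^r$ and $S\subset\uli r$, let $F_S(X)$ be the space of maps
$z\co X\to(\RR^d)^S$ such that, for $i,j\in S$, we have $z_i(x)=z_j(x)$ if and only if
$x_i=x_j$. The stratification of $(\RR^d)^S$ by coincidence patterns is conical. Its exit
simplices therefore form a quasi-category, with an inner fibration to the poset of patterns
\cite[Thm.~A.6.4]{Lurie}. It follows that $F_S(X)\to F_S(X')$ is a fibration for each subcomplex
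$X'\subset X$, and a weak equivalence if the inclusion is inner anodyne.

Let $V(X)$ be the space of families of maps
\[ \{w\in I^r\mid w_i=1\text{ for all }i\in S\}\lra F_S(X), \]
one for each $S$, which are compatible with forgetting coordinates. Define $V_\partial(X)$ in the
same way, using only those $w$ which have a coordinate equal to $0$. These are the standard
models for the homotopy limit of $S\mapsto F_S(X)$, taken over all $S$ and over all
$S\ne\uli r$ respectively. Consequently
\begin{equation} \label{eqn-match}
V(X)\lra V_\partial(X)\times_{V_\partial(X')}V(X')
\end{equation}
is a fibration for $X'\subset X$. An element $\varphi\in\virt_{r-1}$ determines elements of
$V_\partial(K^r)$ and $V(D)$. An extension of $\varphi$ to $\virt_r$ is the same thing as a
$\Sigma_r$-invariant element of $V(K^r)$ which restricts to these. Adding one orbit of simplices
at a time, we see that $\virt_r\to\virt_{r-1}$ is a fibration.

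Let $\Psi(X)$ be the fiber of \eqref{eqn-match}, with $X'=X\cap D$, over the point determined by
$\varphi$. Put $\kappa=(r-1)(d-2)$. We claim that $\Psi(\tau)$ is $\kappa$-connected for every
simplex $\tau$. If $\tau\subset D$, it is a point. Otherwise let $\tau'=\tau\cap D$, fix
$z\in F_{\uli r}(\tau')$, and let $G_S$ be the fiber of $F_S(\tau)\to F_S(\tau')$ over the image
of $z$. Since $V(\tau')\simeq F_{\uli r}(\tau')$, it is enough to show that the cube
$S\mapsto G_S$ is $(\kappa+1)$-cartesian.

If $\tau'$ is empty, then $G_S\simeq\emb(S,\RR^d)$. Taking fibers of the maps which forget the
last point gives the strongly cocartesian $(r-1)$-cube $S\mapsto\RR^d\smin S$, whose edges are
$(d-1)$-connected. That cube is $(1+(r-1)(d-2))$-cartesian by the higher Blakers--Massey theorem
\cite[Thm.~2.3]{Good2}.

If $\tau'$ is not empty, let $v$ be its last vertex, $\tau''$ the face of $\tau$ opposite to
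$\tau'$, and $v'$ the first vertex of $\tau''$. The inclusion of $\tau'\cup[v,v']\cup\tau''$ in
$\tau$ is inner anodyne, and $\tau''$ lies in the open stratum. So $G_S$ is weakly equivalent to
the space of paths in $(\RR^d)^S$ which start at $z(v)$ and move at once into $\emb(S,\RR^d)$.
Restricting to short straight paths gives
\[ G_S\simeq \prod_b\emb(b\cap S,\RR^d), \]
naturally in $S$, where $b$ runs over the blocks of the coincidence pattern of $v$. If there is
one block, this is the cube just discussed. If there are several, each factor is constant in
some direction and the cube is cartesian. The claim is proved.

Induction on $j$ now shows that the fibers of $\Psi(\tau)\to\Psi(\partial\tau)$ are
$(\kappa-j)$-connected for a $j$-simplex $\tau$, and that $\Psi(X)$ is $(\kappa-j)$-connected
for $\dim X\le j$. The space of invariant extensions of $\varphi$ is built from these fibers,
one for each orbit of simplices not in $D$. These simplices have dimension $\le rm$. \qed

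\begin{cor} \label{cor-extend}
If $k(d-m-2)\ge m-1$, then $\virt_\infty\to\virt_k$ is surjective. If $k(d-m-2)\ge m$, then it
is injective on path components.
\end{cor}

\proof For all $r>k$ the fibers in proposition~\ref{prop-extend} are nonempty in the first case
and connected in the second. So points, respectively paths with prescribed lifts of the
endpoints, can be lifted one stage at a time. \qed

\begin{rem} \label{rem-two}
An element of $\virt_2$ gives a $\ZZ/2$-map $\emb(\uli 2,K)\to S^{d-1}$ by taking the direction
between two points of weight $1$. Conversely, such a map $g$ gives an element of $\virt_2$ by
the formula $\varphi_\mu(x)=\mu(x')\,\textup{dist}(x,x')\,g(x,x')$, where $\mu$ has support in
$\{x,x'\}$. If $g$ comes from an embedding $f$, a linear homotopy joins this $\varphi$ to the
virtual embedding determined by $f$.
\end{rem}

\section{Nested configurations} \label{sec-nested}

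\begin{defn} \label{defn-con}
For a space $T$, let $\config(T)$ be the following simplicial set over the nerve of $\fin$. An
$n$-simplex consists of a string $S_0\to\cdots\to S_n$ in $\fin$ and, for each $i$ and each
$a\in S_i$, a map $z_a$ to $T$ from the face of $\Delta^n$ spanned by the vertices $i,\dots,n$.
If $a$ is taken to $b\in S_j$, then $z_b$ must be the restriction of $z_a$. The points $z_a(t)$
for $a\in S_i$ must be distinct whenever $t_i>0$.
\end{defn}

This is the particle model of \cite{BWlong}, with simplices in place of Moore paths. The
reference map $\config(\RR^d)\to\fin$ is a categorical fibration; inner horns are filled by
applying \cite[Thm.~A.6.4]{Lurie} to $(\RR^d)^{S_0}$. Therefore maps to $\config(\RR^d)$ over
$\fin$ need not be derived. A homotopy is a map from $\config(K)\times\Delta^1$, again over
$\fin$.

\begin{defn} \label{defn-real}
A \emph{forest} is a finite poset $\sT$ in which the elements above any given element form a
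chain. Maximal elements are \emph{roots}. A \emph{set of siblings} is either the set of roots or
the set of elements immediately below a given element. A \emph{realization} of $\sT$ in $T$ is a
collection of maps
\[ z_a\co\{w\in I^{\sT}\mid w_a=1\}\lra T \qquad (a\in\sT) \]
such that, if $w_a=w_b=1$, then $z_a(w)=z_b(w)$ holds precisely when $w_e=1$ for some
$e\ge a,b$. We write $R(\sT)$ for the space of realizations in $\RR^d$.
\end{defn}

A realization can be restricted to any subposet, by setting the other coordinates of $w$ equal
to $0$. If $S\subset\sT$ consists of pairwise incomparable elements, evaluation at the vertex
$1_S$ of the cube gives a map $R(\sT)\to\emb(S,\RR^d)$.

\begin{lem} \label{lem-product}
Evaluation gives a weak equivalence $R(\sT)\to\prod_S\emb(S,\RR^d)$, where $S$ runs over the
sets of siblings. If $y$ is a root with nothing below it and we allow $z_y$ to take values in
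$S^d=\RR^d\cup\infty$, the same is true with the corresponding change in the factor for the
roots.
\end{lem}

\proof If all elements are roots, substituting $w+s(1-w)$ for $w$, where $0\le s\le 1$, deforms
$R(\sT)$ to the subspace of constant realizations. Otherwise choose a root $a$ such that
$\sT'=\{b\mid b<a\}$ is nonempty, and let $\sT''=\sT\smin\sT'$. By induction it suffices to show
that the restriction
\[ \rho\co R(\sT)\lra R(\sT')\times R(\sT'') \]
is a weak equivalence. Write $w=(w',t,w^\circ)$ where $w'\in I^{\sT'}$ and $t=w_a$. For
$(\delta,\eta)$ in the target of $\rho$, define $g_\varepsilon(\delta,\eta)=z$ by
\[ z_b(w)=\eta_b(1,w^\circ)\quad(b\in\sT''),\qquad
   z_b(w)=\eta_a(1,w^\circ)+\varepsilon(1-t)\delta_b(w')\quad(b\in\sT'). \]
Since $a$ is a root, $\eta_a(1,w^\circ)$ keeps a positive distance from the other
$\eta_b(1,w^\circ)$. So on any compact family, and for small $\varepsilon>0$, this is a
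realization, and $\rho g_\varepsilon$ is homotopic to the identity.

Now let $z$ range over a compact family in $R(\sT)$. The point $\zeta=z_a(w',1,w^\circ)$ has
distance at least some $\theta>0$ from all $z_b(w',1,w^\circ)$ with $b\in\sT''\smin a$.
Substitute $s+(1-s)t$ for $t$ and let $s$ increase almost to $1$. After this homotopy each $z_b$
is within $\theta/3$ of its value at $t=1$. In particular $z_b=\zeta+\delta_b(w',t,w^\circ)$ for
$b\in\sT'$, with $|\delta_b|<\theta/3$. We can now deform the two groups separately. In $\zeta$
and in the $z_b$ for $b\in\sT''\smin a$, move the argument $t$ to $1$ and then the argument $w'$
to $0$. Multiply $\delta$ gradually by $\varepsilon(1-t)$, and then move the arguments $t$ and
$w^\circ$ of $\delta$ to $0$. The resulting family factors through $g_\varepsilon$.

It follows that $\rho$ induces bijections on homotopy classes of maps from finite complexes. Its
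target is simply connected by induction, so it is a weak equivalence. The argument applies
without change to the variant with $z_y\in S^d$. \qed

\medskip
Realizations arise in the following way. A \emph{cone} in $T$ is a subset $C$ with a homotopy
$(h_\lambda\co C\to C)_{\lambda\in I}$ such that $h_1$ is the identity, $h_\lambda$ is injective
for $\lambda>0$, and $h_0$ is constant. The value of $h_0$ is the \emph{apex}. A \emph{system of
cones} indexed by $\sT$ consists of cones $(C_a,h^a)$ such that $C_a\subset C_b$ if $a<b$, and
$C_a\cap C_b=\emptyset$ if $a$ and $b$ are incomparable. If $a_1<\cdots<a_j$ are the elements
above $a$, put
\begin{equation} \label{eqn-taut}
x_a(w)=h^{a_j}_{1-w_{a_j}}\circ\cdots\circ h^{a_1}_{1-w_{a_1}}(\text{apex of }C_a).
\end{equation}
This is defined for all $w\in I^{\sT}$.

\begin{lem} \label{lem-cones}
\emph{(i)} The $x_a$, restricted to the faces $w_a=1$, form a realization in $T$.

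\emph{(ii)} Let $T=K$. A map $\config(K)\to\config(\RR^d)$ over $\fin$, or an element of
$\virt_\infty$, turns this realization into an element of $R(\sT)$, and homotopies give paths.
For the data induced by an embedding $f$, the result is $(fx_a)$.

Both constructions commute with restriction to subposets of $\sT$.
\end{lem}

\proof Suppose that $w_a=w_b=1$. If $w_e=1$ for some $e\ge a,b$, then $x_a(w)=x_e(w)=x_b(w)$.
Otherwise $a$ and $b$ are incomparable. Just before the maps belonging to their common upper
bounds are applied in \eqref{eqn-taut}, the two points lie in disjoint cones. The remaining maps
are injective. This proves (i).

Triangulate $I^{\sT}$ as the nerve of the poset of subsets of $\sT$. A realization in $T$ is
then the same as a simplicial map from that nerve to $\config(T)$, over the functor which takes
a subset to its set of maximal elements. So we can compose it with a map of configuration
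categories. In the case of $\varphi\in\virt_\infty$, put $z_a(w)=\varphi_\mu(x_a(w))$ where
$\mu=\mu_{x(w),w}$. An element $b$ with $w_b=0$ contributes neither to \eqref{eqn-taut} for the
other elements nor to $\mu$, which gives the last statement. \qed

\section{A complement without an embedding} \label{sec-comp}
If $d\le4$, then $d\ge 2m+2$ and both theorems hold by general position. From now on $d\ge5$.
Choose a triangulation of $K$ with vertex set $\uli N$. By the usual cubical subdivision,
identify $K$ with
\[ \{x\in I^N\mid \max_\nu x_\nu=1\text{ and }\{\nu\mid x_\nu>0\}\text{ is a simplex}\}. \]
This is a union of faces of $I^N$. Let $\sP$ be the poset of these closed faces, including the
empty face, which has dimension $-1$. For $c\in\sP$ let $L_c$ be the union of the faces which do
not contain $c$. Let $\Gamma(c)$ be the cellular cochain complex of $(K,L_c)$, augmented if
$c=\emptyset$, and regraded as follows. It has a basis element $e^\vee$ of degree $d-1-\dim e$
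for each $e\in\sP$ containing $c$. If $K$ were embedded in $S^d$, then $\Gamma(c)$ would compute
the reduced homology of the complement of $K$ near the open star of $c$.

\begin{defn} \label{defn-comp}
A \emph{complement diagram} is a contravariant functor $E$ from $\sP$ to simply connected
spaces, together with a zigzag of natural quasi-isomorphisms between the reduced chain complex
$\tilde C_*E(c)$ and $\Gamma(c)$.
\end{defn}

\begin{prop} \label{prop-comp}
A map $\config(K)\to\config(\RR^d)$ over $\fin$, or an element of $\virt_\infty$, determines a
complement diagram. A homotopy determines a zigzag of natural weak equivalences which respects
the identifications of the homology groups.
\end{prop}

The proof occupies the rest of this section. It relies on a convergence theorem of Bousfield
\cite[Thm.~3.2]{Bousfield}; see also \cite{GoodCosimp}. Totalizations are meant in the derived
sense.

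\begin{thm} \label{thm-bous}
Let $X$ be a cosimplicial space with simply connected terms. Let $N^s_t$ be the normalized part
of $\tilde H_t(X;\ZZ)$ in cosimplicial degree $s$. Suppose that $N^s_t=0$ for $t-s\le1$, and
that only finitely many $N^s_t$ are nonzero for each value of $t-s$. Then $\Tot X$ is simply
connected and $\tilde C_*(\Tot X)\to\Tot \tilde C_*X$ is a quasi-isomorphism.
\end{thm}

\subsection{Cutting $K$ into boxes}
A \emph{box} is a nonempty set $K\cap(J_1\times\cdots\times J_N)$ where the $J_\nu$ are
intervals in $I$, none of which contains both $0$ and $1$. Its \emph{center} has $\nu$-th
coordinate $0$ if $0\in J_\nu$, has $\nu$-th coordinate $1$ if $1\in J_\nu$, and otherwise has
the midpoint of $J_\nu$ as its $\nu$-th coordinate. If $x$ is in the box, then the center lies
in the smallest face containing $x$. So linear contraction to the center makes the box a cone
in~$K$.

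Let $\sA$ be the poset of nonempty open subsets of $(0,1)$ with finitely many components. The
functor $\pi_0\co\sA\to\Delta$ is an $\infty$-categorical localization at the inclusions which
induce bijections on $\pi_0$; see \cite[Prop.~2.19]{AyFr}. So a functor on $\sA$ which takes
these to weak equivalences amounts to a cosimplicial space, and its homotopy limit is the
totalization.

If $A\in\sA$ has $n+1$ components, then the $n+2$ components of $I\smin A$ correspond naturally
to the $n$-simplices of $\Delta^1$. Therefore
\[ U_A=K\cap(I\smin A)^N \]
is a disjoint union of compact boxes. They correspond naturally to the elements of $K_n$, where
$K_\bullet\subset(\Delta^1)^N$ is the $m$-dimensional simplicial subset with realization $K$.

For a nonempty face $c$, let $B(c,A)$ be the box with
\[ J_\nu=[0,\sup A),\qquad J_\nu=(\inf A,1],\qquad J_\nu=(\inf A,\sup A) \]
according as the $\nu$-th coordinate on $c$ is constantly $0$, constantly $1$, or not constant.
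Put $B(\emptyset,A)=K$. A component of $U_A$ is contained in $B(c,A)$ if the corresponding
simplex is not in $L_c$, and is disjoint from $B(c,A)$ otherwise.

Let $\sI=\sP^{\textup{op}}\times\sA$. For $i=(c,A)$ write $U_i=U_A$ and $B_i=B(c,A)$. If
$i\le j$, then $B_i\subset B_j$ and $U_i\supset U_j$. To a nonempty finite chain $\gamma$ in
$\sI$ we associate a poset $\sT_\gamma$ with two kinds of elements:
\begin{itemize}
\item[-] pairs $(i,u)$, where $i\in\gamma$ and $u$ is a component of $U_i$ contained in $B_i$;
\item[-] the elements $i=(c,A)$ of $\gamma$ for which $c\ne\emptyset$.
\end{itemize}
The elements of the second kind keep their order. We put $(j,u')<(i,u)$ if $i<j$ and
$u'\subset u$, and $(i,u)<j$ if $u\subset B_j$. Attach the box $u$ to $(i,u)$ and the box $B_i$
to $i$. Then incomparable elements have disjoint boxes. For two elements of the first kind this
is clear. For $(i,u)$ and $j$ it holds because $u\subset B_j$ if $j\ge i$, while for $j<i$ the
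set $u$ lies in a component of $U_j$. So $\sT_\gamma$ is a forest and the boxes form a system of
cones. By lemma~\ref{lem-cones}, the data in proposition~\ref{prop-comp} give elements
\[ \Phi_\gamma\in R(\sT_\gamma) \]
which are compatible with passage to subchains. Nothing else about the data will be used.

\subsection{One more point}
Enlarge $\sT_\gamma$ to a forest $\sT_\gamma^+$ by an element $y$ which is below all elements of
the second kind and incomparable with all elements of the first kind. If $y$ is a root, we allow
$z_y$ to take values in $S^d$. Let $X_\gamma$ be the homotopy fiber of
$R(\sT^+_\gamma)\to R(\sT_\gamma)$ over $\Phi_\gamma$. For $\gamma'\subset\gamma$, restriction
gives a map $X_\gamma\to X_{\gamma'}$.

Let $i=(c,A)$ be the least element of $\gamma$. The siblings of $y$ are the elements $(i,u)$. By
lemma~\ref{lem-product}, evaluation gives a weak equivalence
\begin{equation} \label{eqn-punct}
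X_\gamma\simeq\RR^d\smin\{\text{one point for each component of $U_i$ in $B_i$}\},
\end{equation}
with $S^d$ in place of $\RR^d$ if $c=\emptyset$. In particular $X_\gamma\to X_{\gamma'}$ is a
weak equivalence when $\gamma$ and $\gamma'$ have the same least element. Define a functor $X$
on $\sI$ by
\[ X(i)=\hocolim_{\gamma\subset\sI_{\le i}}X_\gamma\,. \]
The natural maps $X_{\gamma\cup\{i\}}\to X_\gamma$ are weak equivalences, so this homotopy
colimit can be computed over the chains containing $i$. Among these $\{i\}$ is terminal. Hence
$X(i)\simeq X_{\{i\}}$, and for $i<j$ the map $X(i)\to X(j)$ corresponds to
$X_{\{i\}}\simeq X_{\{i,j\}}\to X_{\{j\}}$.

\begin{lem} \label{lem-linking}
The space $X(c,A)$ is simply connected, with reduced homology concentrated in degree $d-1$. If
$A$ has $n+1$ components, then $H_{d-1}X(c,A)$ is the group of functions $K_n\to\ZZ$ which
vanish on the simplices in $L_c$, taken modulo constants if $c=\emptyset$. This identification
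is natural in $(c,A)$.
\end{lem}

\proof Only the naturality is not immediate from \eqref{eqn-punct}. Suppose first that the value
$\infty$ is never allowed for $z_y$. For an element $e\in\sT_\gamma$ of the first kind, the
value of $z_y-z_e$ at the vertex $1_{\{y,e\}}$ defines a map $X_\gamma\to\RR^d\smin0$, and so a
class $\omega_e\in H^{d-1}(X_\gamma)$. These classes are compatible with restriction to
subchains, and those belonging to the siblings of $y$ form a basis.

If $e<e'$ are of the first kind, the two edges of the cube leading from $1_{\{y,e\}}$ and
$1_{\{y,e'\}}$ to $1_{\{y,e,e'\}}$ show that $\omega_e=\omega_{e'}$. If $e$ is incomparable with
an element $b>y$, the same argument identifies $\omega_e$ with the class defined by $z_b-z_e$.
That class comes from $R(\sT_\gamma)$, so it vanishes on $X_\gamma$. Apply this to
$\gamma=\{i<j\}$. We find that $\omega_{(j,u')}=\omega_{(i,u)}$ if $u'\subset u\subset B_i$, and
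$\omega_{(j,u')}=0$ if $u'$ is disjoint from $B_i$. This is the naturality asserted.

Finally, allowing the value $\infty$ when $c=\emptyset$ kills the homology class of a large
sphere, on which all the $\omega_e$ take the value $1$. \qed

\proof[Proof of proposition~\ref{prop-comp}] Put
\[ E(c)=\holim_{A\in\sA}X(c,A). \]
By lemma~\ref{lem-linking}, $X(c,-)$ takes inclusions which are bijective on $\pi_0$ to weak
equivalences, so it amounts to a cosimplicial space. Its normalized homology $N^s_t$ vanishes
unless $t=d-1$ and $s\le m$, because $K_\bullet$ has dimension $m$. As $d-1-m\ge2$,
theorem~\ref{thm-bous} applies. So $E(c)$ is simply connected and
$\tilde C_*E(c)\simeq\Tot\tilde C_*X(c,-)$.

Since the homology of $X$ is concentrated in one degree, $\tilde C_*X$ is naturally equivalent
to its homology. So $\tilde C_*E(c)$ is naturally equivalent to the simplicial cochain complex
of $(K,L_c)$, reduced if $c=\emptyset$, with degree $s$ placed in degree $d-1-s$. That in turn
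is naturally equivalent to $\Gamma(c)$.

A homotopy of the data gives compatible paths in the spaces $R(\sT_\gamma)$. Taking homotopy
pullbacks over these paths gives a functor which contains the two functors $X$, by weak
equivalences preserving the classes $\omega_e$. \qed

\section{Putting the sphere together} \label{sec-sphere}
Call a complement diagram $E$ \emph{polyhedral} if the $E(c)$ are compact polyhedra and the maps
between them are inclusions of subpolyhedra. Every complement diagram $E$ receives a natural
weak equivalence from a polyhedral one, $E'$, which is also cofibrant as a diagram. Indeed,
suppose that $E'(e)$ has been constructed for all $e\supsetneq c$. The colimit of these is a
compact polyhedron mapping to $E(c)$. Since $E(c)$ is simply connected with finitely generated
homology, it is weakly equivalent to a finite complex, and we can take a simplicial mapping
cylinder for $E'(c)$.

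For polyhedral $E$ we define a subpolyhedron of a join,
\[ Z=Z(E)=\bigcup_{c\in\sP}c*E(c)\ \subset\ K*E(\emptyset). \]
It contains $K$. We write its points as $(x,q,s)$, where $x\in K$, $q\in E(\emptyset)$, and
$s\in I$ is the weight of $q$. For a box $B$ which is open in $K$, with center $b$, let
\[ \Omega_B=\{(x,q,s)\in Z\mid x\in B,\ s<1\}. \]
This is an open neighborhood of $b$ in $Z$. It is the open cone on a compact space, with
contraction
\begin{equation} \label{eqn-contract}
h_\lambda(x,q,s)=(b+\lambda(x-b),\,q,\,\lambda s).
\end{equation}
If $b$ is in the interior of the face $c$, then the projection $\Omega_B\smin K\to E(c)$ is a
homotopy equivalence, as one sees by moving $x$ to $b$. In particular $\Omega_B\smin K$ is
simply connected.

\begin{lem} \label{lem-sphere}
We have $Z\simeq S^d$. For each $x\in K$, the homology $H_*(Z,Z\smin x)$ is concentrated in
degree $d$ and freely generated by the image of a generator $[Z]\in H_d(Z)$.
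\end{lem}

\proof The cells of $Z$ are the joins $c*\tau$, where $c\in\sP$ and $\tau$ is a simplex of
$E(c)$ or empty. For $c_0\in\sP$, the cells with $c\supset c_0$ span a quotient
\[ \bigoplus_{c\supset c_0}c\otimes\tilde C_*E(c) \]
of the augmented cellular chain complex. It computes $H_*(Z,Z\smin x)$ if $x$ is an interior
point of $c_0$, and $\tilde H_*(Z)$ if $c_0=\emptyset$. Filtering by $\dim c$ shows that we may
replace $\tilde C_*E$ by $\Gamma$. Then we have basis elements $c\otimes e^\vee$ of degree
$d+\dim c-\dim e$, for $c_0\subset c\subset e$. Now filter by $\dim e$. The part belonging to
$e$ is the chain complex spanned by the faces of $e$ containing $c_0$, which is acyclic unless
$e=c_0$. So the homology is $\ZZ$ in degree $d$, detected by the coefficient of
$c_0\otimes c_0^\vee$. The cycle $\sum_c\pm\,c\otimes c^\vee$ which corresponds to the identity
of the augmented chain complex of $K$ is a generator for all $c_0$ simultaneously.

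The projection from the level $s=1/2$ of $Z$ to $K$ has simply connected preimages over all open
boxes, so it induces an equivalence of fundamental groupoids. Since $E(\emptyset)$ is simply
connected, van Kampen's theorem shows that $Z$ is simply connected. \qed

\medskip
Let $Z*v$ be the cone on $Z$, and put
\[ Q=(Z*v)\smin K,\qquad Y=Z\smin K. \]
The space $Q$ is contractible. Collapsing $E(\emptyset)*v$ to a point gives a proper map from
$Q$ to $(K*\textup{pt})\smin K$. We identify the target with the open cone $O(K)$, the union of
the rays from the origin through $K\times1\subset\RR^{N+1}$, so that $K$ appears at infinity. We
use the language of bounded topology over $O(K)$ as in \cite{FePe}.

\begin{lem} \label{lem-poincare}
The pair $(Q,Y)$ is a bounded Poincar\'e pair of dimension $d+1$ over $O(K)$. Both $Q$ and $Y$
are boundedly $(-1)$-, $0$- and $1$-connected.
\end{lem}

\proof Say that an open set $\Omega\subset Z$ \emph{satisfies duality} if cap product with $[Z]$
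gives isomorphisms $H^j_c(\Omega)\to H_{d-j}(\Omega)$. By lemma~\ref{lem-sphere}, $Z$ satisfies
duality, and so do the open cones $\Omega_B$. Let $\Omega$ be one of these sets. Cap product
also gives isomorphisms
\[ H^j_c(\Omega\cap K)\lra H_{d-j}(\Omega,\Omega\smin K). \]
This is Alexander duality, and the usual proof applies although $Z$ is not a manifold. Namely,
filter $K$ by skeleta; along each open cell $Z$ is locally a product, and the assertion for that
cell is the statement about local homology in lemma~\ref{lem-sphere}. By the five lemma,
$\Omega\smin K$ satisfies duality.

The open subsets of $O(K)$ given by $x\in B$, $\alpha<s<\beta$ for an open box $B$, together
with those given by $s>\alpha$, form a basis which is closed under nonempty intersections. For a
basic set $O$, let $Y_O\subset Q_O$ be its preimages in $Y$ and $Q$. Reparametrizing $s$
identifies $Y_O$ with $\Omega_B\smin K$, respectively $Z\smin K$. So $Y_O$ satisfies duality.
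The space $Q_O\smin Y_O$ is homeomorphic to $\Omega_B\times\RR$, respectively to the open cone
on $Z$. In both cases it is an open cone, and the cone on $[Z]$ generates the local homology at
the apex. Since $Q_O$ is contractible, it follows that cap product gives isomorphisms
$H_c^j(Q_O,Y_O)\to H_{d+1-j}(Q_O)$.

By Mayer--Vietoris and passage to unions, these two duality statements hold for all open
$O\subset O(K)$. Choose triangulations for which $Q\to O(K)$ is simplicial and the simplices of
$O(K)$ have uniformly bounded diameter. The cap product chain maps are then triangular with
respect to the face relation in $O(K)$, and duality over the open stars says that the diagonal
blocks are chain equivalences. So they have chain homotopy inverses of the same triangular form
\cite[Prop.~4.7]{Ranicki}, and these are bounded.

Every ball in $O(K)$ is contained in a basic set whose diameter is bounded in terms of the
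radius of the ball. For each basic set $O$, the spaces $Y_O$ and $Q_O$ are simply connected.
This gives the last statement. \qed

\medskip
We now quote the bounded $\pi$-$\pi$ theorem of Ferry and Pedersen \cite{FePe}, in combination
with the bounded $h$-cobordism theorem. The relevant Whitehead group is zero, by \cite{PeWe} and
the vanishing of $\textup{Wh}(1)$, $\tilde K_0(\ZZ)$ and the negative $K$-groups of $\ZZ$.

\begin{thm} \label{thm-pipi}
Let $(Q,Y)$ be a bounded Poincar\'e pair of dimension $\ge6$ over the open cone on a compact
polyhedron, where $Q$ and $Y$ are boundedly $(-1)$-, $0$- and $1$-connected. Then every PL
normal invariant of $(Q,Y)$ is realized by a bounded homotopy equivalence from a PL manifold
with boundary. Two bounded homotopy equivalences with the same normal invariant differ, up to
bounded homotopy, by a PL homeomorphism.
\end{thm}

In our case $Q$ is contractible, so there is exactly one normal invariant.

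\begin{prop} \label{prop-realize}
If there exists a complement diagram, then $K$ admits a PL embedding in $\RR^d$.
\end{prop}

\proof We may assume that the diagram is polyhedral. By lemma~\ref{lem-poincare} and
theorem~\ref{thm-pipi}, there are a $d$-manifold $W$ without boundary and a bounded homotopy
equivalence $W\to Y$. Use the proper map $W\to O(K)$ to compactify $W$ to a metrizable space
$M=W\cup K$. The same construction applied to $Y$ gives $Z$. Bounded subsets of $O(K)$ become
small near infinity. So the homotopy equivalence, its inverse and the two homotopies extend
continuously by the identity of $K$. We obtain a homotopy equivalence $M\simeq Z$ relative to
$K$, in which all maps and homotopies preserve the complement of $K$.

It follows that the following properties of $Z$ at a point $x\in K$ are inherited by $M$.
\begin{itemize}
\item[-] It is locally contractible at $x$.
\item[-] Its local homology at $x$ is that of $\RR^d$.
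\item[-] The complement of $K$ is dense, locally connected and locally simply connected at $x$.
\end{itemize}
Since $M$ is finite dimensional, the first two properties make it an ANR homology $d$-manifold.
By the third, any map from a $2$-disk to $M$ can be approximated by maps to $W$. By general
position in $W$, any two such maps can be approximated by maps with disjoint images. So $M$ has
the disjoint disks property.

A connected ANR homology manifold of dimension $\ge5$ which has a manifold point is resolvable,
by Quinn \cite{Quinn}. If it also has the disjoint disks property, it is a manifold, by Edwards'
theorem \cite{Daverman}. So $M$ is a closed manifold homotopy equivalent to $S^d$, and therefore
homeomorphic to $S^d$ by \cite{Newman}. We have found a topological embedding $K\to\RR^d$. By
Bryant \cite{Bryant}, a topological embedding of a polyhedron in codimension $\ge3$ can be
approximated by PL embeddings. \qed

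\proof[Proof of theorem~\ref{thm-exist}] Clearly (i) implies (ii) and (iii). If (iii) holds,
then $\virt_\infty$ is nonempty by corollary~\ref{cor-extend}. So each of (ii) and (iii) gives a
complement diagram, by proposition~\ref{prop-comp}. Now apply
proposition~\ref{prop-realize}. \qed

\section{Recognizing the true complement} \label{sec-iso}
Let $f\co K\to\RR^d$ be a PL embedding. Suppose that the triangulation of $K$ in
section~\ref{sec-comp} has been chosen so that $f$ identifies $K$ with a full subcomplex of a
triangulation of $S^d=\RR^d\cup\infty$ which has $\infty$ as a vertex. Let $E_f(\emptyset)$ be
the subcomplex spanned by the remaining vertices. For a nonempty face $c\in\sP$, let $E_f(c)$ be
the intersection of $E_f(\emptyset)$ with the link of the smallest simplex containing $c$. Then
\[ Z(E_f)=S^d. \]
In particular we have open cones $\Omega_B\subset\RR^d$ for the open boxes $B$. The open star
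$K\smin L_c$ of a nonempty face is an open box, and we write $\Omega_c$ for the corresponding
open cone. If $c=\emptyset$, we read both $\Omega_c$ and $\Omega_{B(c,A)}$ as $S^d$. We omit $f$
from the notation for subsets of $K$.

\begin{lem} \label{lem-compare}
Let $E$ be the complement diagram which proposition~\ref{prop-comp} associates with the data
induced by $f$. There is a zigzag of natural weak equivalences between $E_f$ and $E$. The
resulting isomorphism $\tilde H_*E_f(c)\cong H_*\Gamma(c)$ is Alexander duality for the standard
orientation of $S^d$, up to an automorphism of $H_*\Gamma(c)$ which does not depend on $f$.
\end{lem}

\proof For $i=(c,A)\in\sI$ put
\[ W(i)=\Omega_{B_i}\smin U_A\ \subset\ W'(i)=\Omega_c\smin U_A\,. \]
Both are functors on $\sI$, and their values are simply connected by general position. Let
$\gamma$ be a chain with least element $i$, and let $y_0\in W(i)$. Assign the cone $u$ to
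$(j,u)$, the cone $\Omega_{B_j}$ to $j$, and the cone $\{y_0\}$ to $y$. This is a system of
cones indexed by $\sT_\gamma^+$. The contraction \eqref{eqn-contract} extends the contraction of
$B_j$. So the realization given by lemma~\ref{lem-cones} restricts to $\Phi_\gamma$, and we
obtain a map
\[ W(i)\lra X_\gamma \]
which is natural in $\gamma$. Under \eqref{eqn-punct} it becomes the inclusion of $W(i)$ in the
complement of the centers of the components of $U_A$ in $B_i$. By Alexander duality it is a
homology isomorphism, and so a weak equivalence.

The inclusion $W(i)\to W'(i)$ is also a weak equivalence by Alexander duality. Indeed, a
component of $U_A$ which is not in $B_i$ meets $L_c$ in a contractible set, so it contributes
nothing to $H^*(U_A,U_A\cap L_c)$. Altogether $E(c)\simeq\holim_AW'(c,A)$, naturally in $c$, and
the classes $\omega_e$ correspond to linking numbers.

Inclusion gives a map of simply connected spaces
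\begin{equation} \label{eqn-true}
\Omega_c\smin K\lra\holim_{A\in\sA}W'(c,A).
\end{equation}
By theorem~\ref{thm-bous} and Alexander duality, the induced map on reduced chains is identified
with the restriction
\[ C^*(K,L_c)\lra\holim_{A\in\sA}C^*(U_A,U_A\cap L_c), \]
regraded, and with reduced cochains if $c=\emptyset$. This does not involve $f$. It is a
quasi-isomorphism because $\hocolim_A(U_A\cap L)\to L$ is a weak equivalence for every union of
faces $L$: both sides are contractible for a single face, and the general case follows by
gluing. So \eqref{eqn-true} is a weak equivalence. Finally, the projection
$\Omega_c\smin K\to E_f(c)$ is a homotopy equivalence, natural in $c$. \qed

\proof[Proof of theorem~\ref{thm-unique}] Clearly (i) implies (ii) and (iii). If (iii) holds,
then $f_0$ and $f_1$ determine the same path component of $\virt_\infty$, by
corollary~\ref{cor-extend}. Choose a triangulation of $K$ which is suitable for both embeddings.
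Assuming either (ii) or (iii), proposition~\ref{prop-comp} and lemma~\ref{lem-compare} give a
zigzag of natural weak equivalences between $E_{f_0}$ and $E_{f_1}$ which respects the Alexander
duality isomorphisms. We can represent it by natural weak equivalences
\[ E_{f_0}\longleftarrow E\lra E_{f_1} \]
where $E$ is polyhedral and cofibrant. These induce maps $\beta_j\co Z(E)\to S^d$ extending
$f_j$, for $j=0,1$.

The maps $\beta_0$ and $\beta_1$ have the same degree. Indeed, the degree can be computed in the
local homology at an interior point of a maximal face $c$. There it is determined by the map
$\tilde H_*E(c)\to\tilde H_*E_{f_j}(c)$, and Alexander duality is respected.

Let $(Q,Y)$ be the pair associated with $E$. Coning $\beta_j$ gives a map
\[ (Q,Y)\lra\big(D^{d+1}\smin f_j(K),\ S^d\smin f_j(K)\big) \]
over $O(K)$. It is a homotopy equivalence of pairs over each of the basic open sets in the proof
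of lemma~\ref{lem-poincare}. By the bounded Whitehead theorem \cite{FePe} it is a bounded
homotopy equivalence. Since $(Q,Y)$ has only one normal invariant, theorem~\ref{thm-pipi} gives
a homeomorphism
\[ h\co S^d\smin f_0(K)\lra S^d\smin f_1(K) \]
such that $h\beta_0$ is boundedly homotopic to $\beta_1$ on $Y$. Therefore $h$ extends to a
homeomorphism of $S^d$ with $hf_0=f_1$, and this has degree $1$.

The complement of $f_1(K)$ is connected, so we may arrange that $h(\infty)=\infty$. By Kirby
\cite{Kirby}, an orientation preserving homeomorphism of $\RR^d$ is isotopic to the identity,
as $d\ge5$. So $f_0$ and $f_1$ are joined by a path of topological embeddings
$f_t\co K\to\RR^d$. Each $f_t$ can be approximated by PL embeddings \cite{Bryant}. By Edwards
\cite{Edwards}, any two PL embeddings sufficiently close to a given topological embedding of
codimension $\ge3$ are PL ambient isotopic. So the PL isotopy class of close approximations to
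$f_t$ is a locally constant function of $t$. It follows that $f_0$ and $f_1$ are PL ambient
isotopic. \qed

\begin{thebibliography}{99}
\bibitem{Andrade} R.~Andrade, \emph{From manifolds to invariants of $E_n$-algebras}, MIT thesis, 2010.
\bibitem{AroKru} G.~Arone and V.~Krushkal, \emph{Embedding obstructions in $\RR^d$ from the Goodwillie--Weiss calculus and Whitney disks}, Asian J. Math. 27 (2023).
\bibitem{AyFr} D.~Ayala and J.~Francis, \emph{Factorization homology of topological manifolds}, J. Topology 8 (2015), 1045--1084.
\bibitem{BWlong} P.~Boavida de Brito and M.S.~Weiss, \emph{Spaces of smooth embeddings and configuration categories}, J. Topology 11 (2018), 65--143.
\bibitem{BWcover} P.~Boavida de Brito and M.S.~Weiss, \emph{The configuration category of a covering space}, arXiv preprint, 2023.
\bibitem{BWtorus} P.~Boavida de Brito and M.S.~Weiss, \emph{The torus trick for configuration categories}, arXiv:2401.00799.
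\bibitem{Bousfield} A.K.~Bousfield, \emph{On the homology spectral sequence of a cosimplicial space}, Amer. J. Math. 109 (1987), 361--394.
\bibitem{Bryant} J.L.~Bryant, \emph{Approximating embeddings of polyhedra in codimension three}, Trans. Amer. Math. Soc. 170 (1972), 85--95.
\bibitem{BryMio} J.L.~Bryant and W.~Mio, \emph{Embeddings of homology manifolds in codimension $\ge3$}, Topology 38 (1999), 811--821.
\bibitem{Daverman} R.J.~Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.
\bibitem{Edwards} R.D.~Edwards, \emph{The equivalence of close piecewise linear embeddings}, General Topology Appl. 5 (1975), 147--180.
\bibitem{FePe} S.C.~Ferry and E.K.~Pedersen, \emph{Epsilon surgery theory}, Novikov conjectures, index theorems and rigidity, vol.~2, 167--226, London Math. Soc. Lecture Note Ser. 227, 1995.
\bibitem{FKT} M.H.~Freedman, V.~Krushkal and P.~Teichner, \emph{Van Kampen's embedding obstruction is incomplete for $2$-complexes in $\RR^4$}, Math. Res. Lett. 1 (1994), 167--176.
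\bibitem{Good2} T.G.~Goodwillie, \emph{Calculus II: analytic functors}, K-Theory 5 (1992), 295--332.
\bibitem{GoodCosimp} T.G.~Goodwillie, \emph{A remark on the homology of cosimplicial spaces}, J. Pure Appl. Algebra 127 (1998), 167--175.
\bibitem{Haefliger} A.~Haefliger, \emph{Plongements diff\'erentiables dans le domaine stable}, Comment. Math. Helv. 37 (1962/63), 155--176.
\bibitem{Hopkins} M.J.~Hopkins, \emph{Formulations of cocategory and the iterated suspension}, Ast\'erisque 113--114 (1984), 212--226.
\bibitem{Kirby} R.C.~Kirby, \emph{Stable homeomorphisms and the annulus conjecture}, Ann. of Math. 89 (1969), 575--582.
\bibitem{KraKu} M.~Krannich and A.~Kupers, \emph{$\infty$-operadic foundations for embedding calculus}, arXiv preprint, 2024.
\bibitem{Lurie} J.~Lurie, \emph{Higher algebra}, 2017.
\bibitem{Newman} M.H.A.~Newman, \emph{The engulfing theorem for topological manifolds}, Ann. of Math. 84 (1966), 555--571.
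\bibitem{PeWe} E.K.~Pedersen and C.A.~Weibel, \emph{$K$-theory homology of spaces}, Algebraic topology (Arcata 1986), 346--361, Lecture Notes in Math. 1370, Springer, 1989.
\bibitem{Quinn} F.~Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987), 285--291.
\bibitem{Ranicki} A.~Ranicki, \emph{Algebraic $L$-theory and topological manifolds}, Cambridge Tracts in Math. 102, 1992.
\bibitem{SSS} J.~Segal, A.~Skopenkov and S.~Spie\.z, \emph{Embeddings of polyhedra in $\RR^m$ and the deleted product obstruction}, Topology Appl. 85 (1998), 335--344.
\bibitem{SeSp} J.~Segal and S.~Spie\.z, \emph{Quasi embeddings and embeddings of polyhedra in $\RR^m$}, Topology Appl. 45 (1992), 275--282.
\bibitem{Till1} S.~Tillmann, \emph{Manifold calculus adapted for simplicial complexes}, Homology Homotopy Appl. 21 (2019).
\bibitem{Till2} S.~Tillmann, \emph{Occupants in simplicial complexes}, Algebr. Geom. Topol. 19 (2019).
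\bibitem{TillWeiss} S.~Tillmann and M.S.~Weiss, \emph{Occupants in manifolds}, Manifolds and $K$-theory, Contemp. Math. 682, Amer. Math. Soc., 2017.
\bibitem{Wall} C.T.C.~Wall, \emph{Surgery on compact manifolds}, Academic Press, 1970.
\bibitem{Weber} C.~Weber, \emph{Plongements de poly\`edres dans le domaine m\'etastable}, Comment. Math. Helv. 42 (1967), 1--27.
\bibitem{Weinberger} S.~Weinberger, \emph{The topological classification of stratified spaces}, Univ. of Chicago Press, 1994.
\end{thebibliography}
\end{document}
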